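\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb,hyperref,times}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hdg}{Hdg}

\numberwithin{equation}{section}

\begin{document}

\title[The size of Hodge classes on abelian varieties]{The size of Hodge classes on abelian varieties over number fields}
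\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a polarized abelian variety over a number field $K$. We show that the integral Hodge classes of $A$, in every codimension, have a basis whose norms are polynomially bounded in terms of the Faltings height of $A$, the degree of $K$ and the degree of the polarization. We also bound the discriminant of the Mumford--Tate group. This extends the endomorphism estimate of Masser and W\"ustholz to the Hodge classes which do not come from endomorphisms. We deduce a finite procedure that computes the Hodge classes and the Mumford--Tate group of $A$, and one that decides whether $A$ satisfies the Mumford--Tate conjecture. These results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geqslant 1$ over a number field $K\subset\C$. We write $\Lambda:=H_1(A(\C),\Z)$, we call $h(A)$ the stable Faltings height, and we set
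$$B(A):=\max\{1,\,h(A),\,[K:\Q]\}\,.$$
The distribution of the $\ell$-parts of the groups of points on the reductions of $A$ is governed by the image of the $\ell$-adic representation. For $g=1$, Lombardo and Perucca \cite{LoP} compute this distribution from the ambient group in which the image is open, the level of the image, and its reduction at that level. In higher dimension the ambient group is expected to be the Mumford--Tate group $M$, up to finite index. This group is determined by the Hodge classes on the powers of $A$. To compute it we need to know how large these classes can be, because an approximation of the periods can only rule out classes of bounded size.

Call $\Hdg^k(A)\subseteq H^{2k}(A(\C),\Z)$ the group of integral Hodge classes. There is a unique projector of rational Hodge structures $\pi_k$ from $H^{2k}(A(\C),\Q)$ onto $\Hdg^k(A)\otimes\Q$, and we call $e_k(A)$ the smallest positive integer such that $e_k(A)\,\pi_k$ preserves the integral cohomology. A polarization gives a Euclidean norm on $\Lambda\otimes\R$ and hence on the real cohomology. Our main result is the following:

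\begin{thm}\label{thm-hodge}
There are effectively computable constants $c,\kappa>0$, depending only on $g$, such that for every $k$ we have
$$e_k(A)\leqslant c\cdot B(A)^{\kappa}\,.$$
Moreover, for every polarization of $A_\C$ of degree $\delta$, the group $\Hdg^k(A)$ has a $\Z$-basis consisting of classes of norm at most $c\cdot(\delta B(A))^{\kappa}$.
\end{thm}

Write $\m:=\Lie M$, and call $\Delta(A)$ the absolute value of the discriminant of the form $\tr(xy)$ on the lattice $\m\cap\End(\Lambda)$. Let $G_\ell$ be the identity component of the Zariski closure of the image of the $\ell$-adic representation.

\begin{thm}\label{thm-disc}
With constants as above, we have $\Delta(A)\leqslant c\cdot B(A)^{\kappa}$. There is also a positive integer $N\leqslant c\cdot B(A)^\kappa$ such that, for every prime $\ell\nmid 2N$, the Zariski closures of $M_{\Q_\ell}$ and of $G_\ell$ in $\GL_{T_\ell A}$ are reductive group schemes over $\Z_\ell$.
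\end{thm}

Recall that the Mumford--Tate conjecture for $A$ predicts $G_\ell=M_{\Q_\ell}$ for all $\ell$. Theorem \ref{thm-hodge} has the following computational consequences, where $A$ is given as in Section \ref{subsec-input}.

\begin{thm}\label{thm-compute}
There is a finite procedure which, for any abelian variety $A$ over a number field, computes the groups $\Hdg^k(A)$ and the Mumford--Tate group (through its Lie algebra $\m\subseteq\End(\Lambda\otimes\Q)$).
\end{thm}

\begin{thm}\label{thm-decide}
There is a finite procedure which, for any abelian variety $A$ over a number field, decides whether the Mumford--Tate conjecture holds for $A$. If it holds, then for any given prime $\ell$ the procedure also finds an integer $n_0$ such that the image of the $\ell$-adic representation contains all elements of $M(\Q_\ell)\cap\GL(T_\ell A)$ that are congruent to the identity modulo $\ell^{n_0}$.
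\end{thm}

We do not prove any new case of the Hodge conjecture or of the Mumford--Tate conjecture, and we assume neither.

For divisor classes, Theorem \ref{thm-hodge} is essentially the endomorphism estimate of Masser and W\"ustholz \cite{MW94}, made explicit by Gaudron and R\'emond \cite{GR14,GR23}. To our knowledge there was no such estimate for Hodge classes in general, for instance for those on the powers of Mumford's fourfolds (see Example \ref{exa-mumford}). The closure of $G_\ell$ is reductive for large $\ell$ by work of Larsen--Pink \cite{LP95} and Wintenberger \cite{Win}. Zywina \cite{Zyw19} has a quantitative version, in which the bound involves either the norm of an auxiliary prime or, under the Generalized Riemann Hypothesis, the ramified primes and those of bad reduction.

The computability of Hodge classes is discussed by Simpson \cite{Sim}. Poonen, Testa and van Luijk \cite{PTvL} compute groups of cycle classes under the Tate conjecture; for endomorphism rings see also \cite{Lom}. Zywina \cite{Zyw22} determines monodromy groups from Frobenius polynomials assuming, among other things, the Mumford--Tate conjecture.

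The proof of Theorem \ref{thm-hodge} uses no transcendence theory beyond the known estimates for isogenies and endomorphisms. We do not know that the Galois image is Zariski dense in $M$, but by Faltings' theorem the two span the same associative algebra. The known estimates imply that the order spanned by the Galois image is close to its dual, so every order containing it is close to it as well. After a finite extension of $\Q_\ell$, one such order contains a split integral model of $M$. This gives a lattice, close to the Tate module, on which the projector $\pi_k$ has a denominator bounded in terms of $g$.

Section \ref{sec-local} contains this local argument for an arbitrary compact group. In Section \ref{sec-global} we bound the loss for all primes at once, see Theorem \ref{thm-defect}. Section \ref{sec-tests} collects the tests from which our procedures are built, and the four theorems above are deduced in Section \ref{sec-proofs}.

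\begin{rem}
Theorem \ref{thm-disc} and its proof have two further consequences:
\begin{itemize}
\item On any set of $g$-dimensional abelian varieties for which $h(A)$ is bounded by a polynomial in $[K:\Q]$, we have $[K:\Q]\gg\Delta(A)^{\varepsilon}$ for some $\varepsilon>0$. Such lower bounds for Galois orbits are needed for the Zilber--Pink conjecture; for the case of PEL type see \cite{DO,Bha}.
\item Our bounds depend on $A$ only through $g$ and the two quantities in Theorem \ref{thm-MW}. By \cite{Rem}, Coleman's conjecture on endomorphism rings thus implies that $e_k(A)$ and $\Delta(A)$ are bounded in terms of $g$ and $[K:\Q]$.
\end{itemize}
\end{rem}

\section{Compact subgroups of $\GL_n(\Z_\ell)$ and their envelopes}\label{sec-local}

\subsection{The defect}
Fix a prime $\ell$ and a free $\Z_\ell$-module $T$ of rank $n$, and write $V:=T\otimes\Q_\ell$. Let $\Gamma$ be a closed subgroup of $\GL(T)$ which acts semisimply on $V$. We call $O\subseteq\End(T)$ the $\Z_\ell$-span of $\Gamma$ and $R\subseteq \End(V)$ its $\Q_\ell$-span. The algebra $R$ is semisimple, so the form $\tr(xy)$ is nondegenerate on it (all traces are taken on $V$). We may then consider the dual lattice
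$$O^\vee:=\{x\in R:\ \tr(xO)\subseteq\Z_\ell\}\,.$$

\begin{defi}
The \emph{defect} of $\Gamma$ is the smallest power $d\geqslant 1$ of $\ell$ such that $d\,O^\vee\subseteq\End(T)$. An \emph{envelope} of $\Gamma$ is a connected reductive subgroup $G$ of $\GL_V$ such that $\Gamma\subseteq G(\Q_\ell)$, and such that $G$ and $\Gamma$ have the same commutant in $\End(V)$.
\end{defi}

By the double commutant theorem, an envelope is contained in the linear subvariety $R$ of $\End(V)$. For the rest of this section, $G$ is an envelope of $\Gamma$ and $d$ is the defect.

\subsection{A lattice for a split model}
If $E$ is a finite extension of $\Q_\ell$, a \emph{split model} of $G_E$ is a split reductive group scheme $\cG$ over $\cO_E$ together with an identification of its generic fibre with $G_E$. The following lemma is well known.

\begin{lem}\label{lem-BT}
There are a finite extension $E$ of $\Q_\ell$ and a split model $\cG$ of $G_E$ such that $\Gamma\subseteq\cG(\cO_E)$.
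\end{lem}
\begin{proof}
Choose $E$ so that $G_E$ is split, and let $\cG$ be any split model. A bounded subgroup of the $E$-points of a split semisimple group can be conjugated into the integral points after a finite extension of $E$, see \cite[Proposition 8]{Ser96} or \cite[Lemma 2.4]{Lar}. Indeed, it fixes the barycentre of a facet of the Bruhat--Tits building, and such a point becomes conjugate to the origin over a sufficiently ramified extension.

We apply this to the image of $\Gamma$ in $G^{\ad}(E)$. After enlarging $E$ and changing the model by an element of $G^{\ad}(E)$, this image lies in $\cG^{\ad}(\cO_E)$. The image of $\Gamma$ in the split torus $\cG/\cG^{\der}$ is compact and hence integral. The morphism $\cG\to\cG^{\ad}\times\cG/\cG^{\der}$ is finite, so the valuative criterion of properness gives $\Gamma\subseteq\cG(\cO_E)$.
\end{proof}

\begin{thm}\label{thm-lattice}
Let $E$ and $\cG$ be as in Lemma \ref{lem-BT}, and write $T_E:=T\otimes\cO_E$. There is an $\cO_E$-lattice $L$ in $V\otimes E$ such that the action of $G_E$ extends to an action of $\cG$ on $L$, and such that
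\begin{equation}\label{eq-sandwich}
d\,L\subseteq T_E\subseteq L\,.
\end{equation}
\end{thm}
\begin{proof}
The action of $G_E$ extends to an action of $\cG$ on some lattice $L'$, see \cite[I.10.4]{Jan}. Consider the order
$$\mathcal R:=(R\otimes E)\cap\End(L')\,.$$
It is a direct summand of $\End(L')$, so it defines a closed subscheme of the affine space $\End(L')$. The morphism $\cG\to\End(L')$ factors through this subscheme, because this holds on the generic fibre and $\cG$ is flat. Consequently $\cG$ acts on every lattice which is stable under $\mathcal R$, and in particular on $L:=\mathcal R\cdot T_E$. We clearly have $T_E\subseteq L$.

Since $\Gamma\subseteq\cG(\cO_E)$, we have $O\subseteq\mathcal R$. The elements of $\mathcal R$ have integral trace, so we get $\tr(\mathcal R\cdot O)\subseteq\cO_E$, which means $\mathcal R\subseteq O^\vee\otimes\cO_E$. We deduce $d\,\mathcal R\subseteq\End(T_E)$ and hence $dL\subseteq T_E$.
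\end{proof}

\subsection{The projector onto the invariants}
Call $G^1$ the identity component of $G\cap\SL_V$.

\begin{prop}\label{prop-projector}
There is a computable positive integer $C_n$, depending only on $n$, with the following property. If $0\leqslant j\leqslant n$ and $\pi$ is the $G^1$-equivariant projector of $\bigwedge^jV^*$ onto its $G^1$-invariants, then $C_n\,d^{\,j}\pi$ preserves $\bigwedge^jT^*$.
\end{prop}
\begin{proof}
Let $E$, $\cG$ and $L$ be as in Theorem \ref{thm-lattice}. From \eqref{eq-sandwich} we get
$$d^{\,j}\textstyle\bigwedge^jT_E^*\subseteq\bigwedge^jL^*\subseteq\bigwedge^jT_E^*\,,$$
so it suffices to find $C_n$ such that $C_n\pi$ preserves $\bigwedge^jL^*$.

We have $G^1=Z^1\cdot G^{\der}$ for a subtorus $Z^1$ of the central torus of $G$. Thus $\pi$ is the product of the projector onto the $Z^1$-invariants and the projector onto the $G^{\der}$-invariants. The central torus of $\cG$ is split, so $\bigwedge^jL^*$ is the direct sum of its weight spaces for this torus, and the first projector preserves it.

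Now consider the second projector. The root vectors $e_\alpha$ and the coroots $H_\alpha$ of a Chevalley basis in $\Lie\cG$ span over $\Z$ a form $\mathfrak s$ of $\Lie G_E^{\der}$, which depends only on the root system. Let $\Omega$ be the Casimir element for the Killing form, multiplied by the absolute value of the discriminant of that form on $\mathfrak s$. Then $\Omega$ is a sum of products of two elements of $\mathfrak s$, so it preserves $\bigwedge^jL^*$. It acts as zero on the trivial representation, and as a positive rational number on every other irreducible representation. The second projector is therefore $p(\Omega)$, where
$$p(X):=\prod_a\,(1-X/a)$$
and $a$ runs over the nonzero eigenvalues of $\Omega$ on $\bigwedge^jV^*\otimes E$.

The polynomial $p\in\Q[X]$ depends only on $j$, on the root system and on the highest weights of $V$ for $G^{\der}$. Since $V$ is a faithful representation of dimension $n$, these data lie in a finite list which can be computed from $n$. We take as $C_n$ a common denominator for all the resulting polynomials.
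\end{proof}

\subsection{The discriminant and the Zariski closure}
Let $S$ be a maximal torus of $G$ over an algebraic closure. We view its cocharacter group $X_*(S)$ inside $\Lie S$, so that the trace form is integral and positive definite on $X_*(S)$. The eigenvalues of a coroot $H_\alpha$ on $V$ are integers, symmetric about zero, of absolute value less than $n$. We thus get a positive integer by setting
\begin{equation}\label{eq-D}
D(G):=\operatorname{disc}X_*(S)\cdot\prod_{\alpha}\frac{\tr(H_\alpha^2)}{2}\,,
\end{equation}
where $\alpha$ runs over all roots. This number does not change if we extend the ground field.

\begin{prop}\label{prop-disc}
The discriminant of the trace form on $\Lie G\cap\End(T)$ divides $D(G)\cdot d^{\,2\dim G}$ in $\Z_\ell$. If $d=1$ and $\ell\neq2$, the Zariski closure of $G$ in $\GL_T$ is reductive over $\Z_\ell$.
\end{prop}
\begin{proof}
We keep the notation of Theorem \ref{thm-lattice}, and we take for $S$ a split maximal torus of $\cG$. The lattice $\Lie\cG$ is the orthogonal sum of $X_*(S)\otimes\cO_E$ and of the planes spanned by the pairs of isotropic vectors $e_\alpha,e_{-\alpha}$. With the normalization $[e_\alpha,e_{-\alpha}]=H_\alpha$ we have
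$$\tr(H_\alpha^2)=\tr(e_\alpha\,[e_{-\alpha},H_\alpha])=2\tr(e_\alpha e_{-\alpha})\,,$$
so $\Lie\cG$ has discriminant $\pm D(G)$. Since $\Lie\cG$ preserves $L$, by \eqref{eq-sandwich} we know that $d\cdot\Lie\cG$ is a sublattice of $(\Lie G\cap\End(T))\otimes\cO_E$. This proves the first assertion.

If $d=1$ then $L=T_E$, and we have a homomorphism $\cG\to\GL_{T_E}$ which is a closed immersion on the generic fibre. For a reductive source and odd residue characteristic, such a homomorphism is a closed immersion by \cite[Corollary 1.3]{PY}. Schematic closure commutes with flat base change, so the closure of $G$ becomes isomorphic to $\cG$ over $\cO_E$ and hence it is reductive.
\end{proof}

\section{The defect of the $\ell$-adic representations}\label{sec-global}

\subsection{Notation and known results}\label{subsec-known}
From now on $n:=2g$. The letters $c$ and $\kappa$ denote effectively computable constants that depend only on $g$ and may increase from one occurrence to the next. We identify $T_\ell A$ with $\Lambda\otimes\Z_\ell$, and we call $\Gamma_\ell\subseteq\GL(T_\ell A)$ the Galois image.

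We replace $K$ by $K(A[3])$, which multiplies $B(A)$ by at most $3^{n^2}$ and is harmless for all our theorems. The eigenvalues of an element of $\Gamma_3$ now generate a torsion-free group, so the Zariski closure of $\Gamma_3$ is connected. The group of components does not depend on $\ell$ by a theorem of Serre (see \cite[Section 2]{Zyw19}), so $\Gamma_\ell$ is Zariski dense in $G_\ell$ for every $\ell$. In particular $\End_K(A)=\End(A_\C)$, and we denote this ring by $\End(A)$.

By Faltings \cite{Fal}, the group $\Gamma_\ell$ acts semisimply and has commutant $\End(A)\otimes\Q_\ell$. By Deligne \cite{Del} we have $G_\ell\subseteq M_{\Q_\ell}$. Since $M$ is connected and reductive with commutant $\End(A)\otimes\Q$, we obtain:

\begin{lem}\label{lem-envelope}
For every prime $\ell$, both $G_\ell$ and $M_{\Q_\ell}$ are envelopes of $\Gamma_\ell$.
\end{lem}

Our Diophantine input is the following result, valid for abelian varieties over any number field.

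\begin{thm}[Masser--W\"ustholz, Gaudron--R\'emond]\label{thm-MW}\
\begin{enumerate}
\item[(i)] If $A'$ is isogenous to $A$ over $K$, there is a $K$-isogeny $A\to A'$ of degree at most $c\cdot B(A)^\kappa$.
\item[(ii)] The discriminant of the form $\tr(xy)$ on $\End_K(A)\subseteq\End(\Lambda)$ has absolute value at most $c\cdot B(A)^\kappa$.
\end{enumerate}
\end{thm}

For (i) see \cite{MW95} and \cite[Th\'eor\`eme 1.4]{GR14}. Part (ii) is proved in \cite{MW94} for the Rosati form, with a polynomial dependence on the degree of a polarization. The two discriminants have the same absolute value because an involution has determinant $\pm1$, and there is a polarization of degree at most $c\cdot B(A)^\kappa$ by \cite[Th\'eor\`eme 1.1]{GR14}. Explicit constants for both parts are given in \cite{GR23}.

\subsection{The product of the defects}
Call $d_\ell$ the defect of $\Gamma_\ell$. The next statement is a quantitative form of Faltings' theorem, of the same kind as those in \cite{MW95b,GR23}. We derive it from Theorem \ref{thm-MW}.

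\begin{thm}\label{thm-defect}
We have $d_\ell=1$ for almost all $\ell$, and the integer $N:=\prod_\ell d_\ell$ satisfies $N\leqslant c\cdot B(A)^\kappa$.
\end{thm}
\begin{proof}
Let $R$ be the commutant of $\End(A)$ in $\End(\Lambda\otimes\Q)$. By Faltings' theorem, the $\Q_\ell$-span of $\Gamma_\ell$ is $R_\ell:=R\otimes\Q_\ell$. Call $O_\ell$ the $\Z_\ell$-span of $\Gamma_\ell$, and write $O'_\ell:=R_\ell\cap\End(T_\ell A)$. Let $m_\ell$ be the exponent of the finite group $O'_\ell/O_\ell$.

\emph{The product of the $m_\ell$ is at most $c\cdot B(A)^\kappa$.} We let $\Gamma_\ell$ act on $\End(T_\ell A)$ by left multiplication, and we identify this module with $T_\ell(A^n)$. It contains the Galois-stable lattice
$$U_\ell:=O_\ell+m_\ell\End(T_\ell A)\,,$$
for which we have $U_\ell\cap R_\ell=O_\ell+m_\ell O'_\ell=O_\ell$.

Fix a finite set $\Sigma$ of primes. There is a $K$-isogeny $\psi:A'\to A^n$ such that $\psi(T_\ell A')=U_\ell$ for all $\ell\in\Sigma$. Since $h(A^n)=n\,h(A)$, Theorem \ref{thm-MW} (i) gives a $K$-isogeny $\varphi:A^n\to A'$ of some degree $q\leqslant c\cdot B(A)^\kappa$. For $\ell\in\Sigma$ the lattice $W_\ell:=\psi\varphi(T_\ell(A^n))$ satisfies
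$$q\,U_\ell\subseteq W_\ell\subseteq U_\ell\,.$$
The endomorphism $\psi\varphi$ commutes with $\Gamma_\ell$ and hence with $R_\ell$, so $W_\ell$ is stable under left multiplication by $O'_\ell$. As $1\in U_\ell$, we have $q\in W_\ell$ and therefore
$$q\,O'_\ell\subseteq W_\ell\cap R_\ell\subseteq O_\ell\,.$$
Thus $\prod_{\ell\in\Sigma}m_\ell$ divides $q$. The bound on $q$ does not depend on $\Sigma$, so the claim follows.

\emph{The orthogonal projector onto $R$ has denominator at most $c\cdot B(A)^\kappa$.} Let $(b_i)$ be a $\Z$-basis of $\End(A)$, and let $(b_i^*)$ be the dual basis of $\End(A)\otimes\Q$ for the trace form. If $\mathfrak d$ is the absolute value of the discriminant, we have $\mathfrak d\,b_i^*\in\End(A)$. For $x\in\End(\Lambda\otimes\Q)$ define
$$P(x):=\sum_i b_i\,x\,b_i^*\qquad\text{and}\qquad z:=P(1)\,.$$
The tensor $\sum b_i\otimes b_i^*$ is symmetric, and for all $a\in\End(A)$ we have $\sum ab_i\otimes b_i^*=\sum b_i\otimes b_i^*a$. So $P$ takes values in $R$, the element $z$ is central in $R$, and we have
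\begin{equation}\label{eq-P}
\tr(P(x)\,r)=\tr(x\,r\,z)\qquad\text{for all $r\in R$}\,.
\end{equation}
Consider a simple factor $\operatorname{Mat}_s(\C)$ of $\End(A)\otimes\C$, and let $t$ be the multiplicity of its simple module in $\Lambda\otimes\C$. The basis dual to the elementary matrices $E_{ij}$ consists of the matrices $E_{ji}/t$, so on this factor $z$ is the scalar $s/t$. In particular $z$ is invertible, and by \eqref{eq-P} the orthogonal projector onto $R$ is
$$\pi_R=z^{-1}P=(\mathfrak dz)^{-1}\cdot\mathfrak dP\,.$$
The map $\mathfrak dP$ preserves $\End(\Lambda)$. The element $\mathfrak dz$ lies in $\End(\Lambda)$, and its determinant $N_1$ satisfies $1\leqslant N_1\leqslant(n\mathfrak d)^n$. So $N_1\pi_R$ preserves $\End(\Lambda)$, and the claim follows from Theorem \ref{thm-MW} (ii).

\emph{Conclusion.} The lattice $\End(T_\ell A)$ is self-dual and $O'_\ell$ is a direct summand of it, so the dual of $O'_\ell$ in $R_\ell$ is $\pi_R(\End(T_\ell A))$. Dualizing the inclusion $m_\ell O'_\ell\subseteq O_\ell$ we get
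$$N_1m_\ell\,O_\ell^\vee\subseteq N_1\,\pi_R(\End(T_\ell A))\subseteq\End(T_\ell A)\,.$$
Hence $d_\ell$ divides $N_1m_\ell$ for every $\ell$, and $N$ divides $N_1\prod_\ell m_\ell$.
\end{proof}

\subsection{The generators of the Mumford--Tate group}\label{subsec-mu}
Let $\mu\in\End(\Lambda\otimes\C)$ be the projector onto the $(-1,0)$-part of the Hodge decomposition, which is the derivative of the Hodge cocharacter. By definition, $M_\C$ is generated by the images of the $\operatorname{Aut}(\C)$-conjugates of this cocharacter. As we are in characteristic zero, $\m\otimes\C$ is generated as a Lie algebra by the elements $\sigma\mu$ with $\sigma\in\operatorname{Aut}(\C)$.

\begin{lem}\label{lem-DM}
We have $D(M)\leqslant n^{3n^2}$.
\end{lem}
\begin{proof}
Let $S$ be a maximal torus of $M_\C$, of rank $r$. Let $X\subseteq X_*(S)\otimes\Q$ be the span of the cocharacters whose weights on $\Lambda\otimes\C$ lie in $\{0,1\}$. This space is stable under the Weyl group, and it contains a conjugate of every $\sigma\mu$. So $X$ surjects onto $X_*(M/M^{\der})\otimes\Q$. Moreover, every simple factor has a root $\alpha$ such that $\langle\alpha,x\rangle\neq0$ for some $x\in X$. Reflecting $x$ we find that the coroot of $\alpha$ lies in $X$, and hence so do all coroots of that factor. We deduce $X=X_*(S)\otimes\Q$.

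Thus $X_*(S)$ contains $r$ independent vectors $x$ with $\tr(x^2)\leqslant n$, and its discriminant is at most $n^r$ by Hadamard's inequality. Each of the other $\dim M-r$ factors in \eqref{eq-D} is at most $n^3$.
\end{proof}

\section{Finite tests}\label{sec-tests}

\subsection{The input}\label{subsec-input}
The number field $K$ is given with a specified complex embedding, and $A$ is given by equations over $K$ for a projective embedding and for the group law. We use the following standard computations.
\begin{enumerate}
\item For smooth projective varieties over $\overline\Q\subset\C$, semi-algebraic triangulations allow us to compute the Betti cohomology with its products, pullbacks and pushforwards, and the class of any given cycle. See \cite{Sim,PTvL}.
\item By integrating a basis of regular $1$-forms along a basis of $\Lambda$, we can approximate the complex structure $J$ on $\Lambda\otimes\R$ to any prescribed precision.
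\item We can compute an upper bound for $h(A)$. Indeed, over $\overline\Q$ we may pass to an isogenous principally polarized abelian variety, which changes the height by at most half the logarithm of the degree of the isogeny. We then use the explicit comparison with the height of a theta null point \cite{Paz}.
\item We can compute the fields $K(A[m])$, a finite set containing the primes of bad reduction, and the characteristic polynomial of Frobenius at any prime outside this set.
\end{enumerate}

\subsection{Testing a single class}
The next lemma is Simpson's argument from \cite{Sim}, with a theorem of Andr\'e in place of the Hodge conjecture.

\begin{lem}\label{lem-single}
We can decide whether a given class $x\in H^{2k}(A(\C),\Z)$ is a Hodge class.
\end{lem}
\begin{proof}
The class $x$ is Hodge if and only if it is killed by $J$, acting as a derivation. If it is not Hodge, a sufficiently precise approximation of $J$ shows this.

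By \cite[Th\'eor\`eme 0.6.2]{And}, the rational Hodge classes on $A$ are exactly the motivated classes. These are the linear combinations of classes of the form $\mathrm{pr}_{A*}(\alpha\cup *\beta)$, where $Y$ is a smooth projective complex variety, $\alpha$ and $\beta$ are classes of algebraic cycles on $A\times Y$, and $*$ is the Lefschetz involution for a product polarization. We may take $Y$, its polarization and the two cycles to be defined over $\overline\Q$: they spread out over a connected $\overline\Q$-variety, and after shrinking it the resulting class on $A$ is constant in the family. The involution $*$ is obtained from the cup product by linear algebra. So we can enumerate the motivated classes, and if $x$ is Hodge it eventually appears in the list.

We run the two searches in parallel, and exactly one of them terminates.
\end{proof}

\subsection{From Hodge classes to the Mumford--Tate group}

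\begin{lem}\label{lem-recover}
The Lie algebra $\m$ can be computed from $\Hdg^1(A^2)$ and $\Hdg^2(A^4)$.
\end{lem}
\begin{proof}
Write $V:=\Lambda\otimes\Q$. Using the K\"unneth decomposition and a polarization, the given groups determine the commutant $\mathcal D=\End(A)\otimes\Q$ of $M$ on $V$, and the commutant $\mathcal E$ of $M$ on $\End(V)$. Call $F$ the centre of $\mathcal D$. We have $\m=\m^{\der}\oplus\mathfrak z$, and the centre $\mathfrak z$ is contained in $F$.

\emph{The derived algebra.} By linear algebra we can compute
$$\mathfrak h:=\{x\in\End(V):\ \ad x\text{ commutes with }\mathcal E\}\,,$$
which is a Lie algebra containing $\m$. Let $x\in\mathfrak h$. Since $\mathcal E$ contains the left multiplications by the elements of $\mathcal D$, we know that $x$ commutes with $\mathcal D$. Since $\mathcal E$ contains a projector onto $\m^{\der}$, we know that $x$ normalizes $\m^{\der}$. All derivations of $\m^{\der}$ are inner, so we can write $x=y+x'$, where $y\in\m^{\der}$ and $x'$ commutes with $\m^{\der}$. The element $x'$ also commutes with $\mathcal D\supseteq\mathfrak z$, thus it commutes with $\m$ and we get $x'\in F$. This shows $\m\subseteq\mathfrak h\subseteq\m^{\der}\oplus F$, and hence $\m^{\der}=[\mathfrak h,\mathfrak h]$.

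\emph{The centre.} The orthogonal projector $\pi_F:\End(V)\to F$ for the trace form kills $\m^{\der}$ and is the identity on $\mathfrak z$. By Section \ref{subsec-mu}, the space $\mathfrak z\otimes\C$ is then spanned by the $\operatorname{Aut}(\C)$-conjugates of $\pi_F(\mu)$. We have
$$\pi_F(\mu)=\sum_\varepsilon\frac{\tr(\varepsilon\mu)}{\tr(\varepsilon)}\,\varepsilon\,,$$
where $\varepsilon$ runs over the primitive idempotents of $F\otimes\overline\Q$. The numbers $\tr(\varepsilon\mu)$ are integers, so they can be read off an approximation of $J$. We thus know $\pi_F(\mu)\in F\otimes\overline\Q$ exactly, and we can compute $\mathfrak z$.
\end{proof}

\subsection{Two tests for the Galois image}
Fix a prime $\ell$. For a matrix $\gamma$, call $\chi(\gamma)\in\mathbb A^n$ the vector of coefficients of its characteristic polynomial. The following test is an application of Faltings' method for comparing Galois representations \cite{Fal}.

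\begin{lem}\label{lem-faltings}
Given $f\in\Q[X_1,\dots,X_n]$, we can decide whether $f\circ\chi$ vanishes on $\Gamma_\ell$.
\end{lem}
\begin{proof}
Suppose that $f\circ\chi$ has degree at most $s$ in the entries of a matrix. Consider the Galois representation $\rho$ on $W:=\bigoplus_{i=0}^s(T_\ell A)^{\otimes i}$, and call $w$ its rank. On $\Gamma_\ell$ we have $f\circ\chi=\lambda\circ\rho$ for some linear form $\lambda:\End(W)\to\Q_\ell$.

Let $\Sigma$ be a finite set of primes of $K$ containing those above $\ell$ and those of bad reduction. By the effective form of Hermite's theorem, we can list the Galois extensions of $K$ that have degree at most $\ell^{w^2}$ and are unramified outside $\Sigma$. By searching, we find a finite set $\mathcal P$ of primes outside $\Sigma$ whose Frobenius classes cover the Galois group of each of these extensions.

Let $\mathcal A$ be the $\Z_\ell$-span of the image of $\rho$. The extension cut out by the homomorphism $\Gal(\overline K/K)\to(\mathcal A/\ell\mathcal A)^\times$ is in our list. By Nakayama's Lemma, $\mathcal A$ is thus spanned by the conjugates of the Frobenius elements at the primes in $\mathcal P$. Since $f\circ\chi$ is a class function, it vanishes on $\Gamma_\ell$ if and only if $f$ vanishes on the Frobenius polynomials at these primes. These polynomials have integer coefficients, so this is a finite verification.
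\end{proof}

For a closed subgroup $\Gamma$ of $\GL(T_\ell A)$, we write $\Gamma[j]$ for the kernel of the reduction modulo $\ell^j$, and we set $a_j(\Gamma):=[\Gamma[j]:\Gamma[j+1]]$.

\begin{lem}\label{lem-level}
Suppose that $\Gamma\subseteq G(\Q_\ell)$ for some algebraic subgroup $G$ of $\GL_{V_\ell A}$. For $j\geqslant2$ we have $a_j(\Gamma)\leqslant a_{j+1}(\Gamma)\leqslant\ell^{\dim G}$. If $\Gamma$ is open in $G(\Q_\ell)$, we have $a_j(\Gamma)=\ell^{\dim G}$ for all large $j$.
\end{lem}
\begin{proof}
For $j\geqslant2$ and $\gamma\in\Gamma[j]$ we have $\log\gamma\in\Lie G$ and $\log\gamma\equiv\gamma-1\pmod{\ell^{j+1}}$. Thus $\ell^{-j}\log$ embeds $\Gamma[j]/\Gamma[j+1]$ in the reduction modulo $\ell$ of $\Lie G\cap\End(T_\ell A)$, which has $\ell^{\dim G}$ elements. The images increase with $j$ because $\log\gamma^\ell=\ell\log\gamma$. If $\Gamma$ is open, the exponential map shows that the embedding is surjective for large $j$.
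\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{The estimates}
Let $N=\prod_\ell d_\ell$ be as in Theorem \ref{thm-defect}.

\begin{proof}[Proof of Theorem \ref{thm-hodge}]
We may suppose $0\leqslant k\leqslant g$. Write $H:=H^{2k}(A(\C),\Z)=\bigwedge^{2k}\Lambda^*$. The Hodge classes are the invariants of the Hodge group $M^1$, and $\pi_k$ is the $M^1$-equivariant projector onto them. By Lemma \ref{lem-envelope} and Proposition \ref{prop-projector}, the map $C_nN^{2k}\pi_k$ preserves $H\otimes\Z_\ell$ for every $\ell$. So $e:=e_k(A)$ divides $C_nN^{2k}$, and the first assertion follows from Theorem \ref{thm-defect}.

Now consider a polarization of degree $\delta$. Its Riemann form gives an embedding $\Lambda\to\Lambda^*$ of index $\delta$. It also induces a nondegenerate symmetric form $Q$ on $H\otimes\Q$, for which the dual lattice of $H$ satisfies
$$\delta^{2k}H\subseteq H^\vee\subseteq H\,.$$
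The Euclidean product on $H\otimes\R$ is $Q(x,Jy)$, where $J$ now acts as an automorphism. As $J$ fixes the classes of type $(k,k)$, on $Y:=\Hdg^k(A)$ the form $Q$ is the Euclidean product.

The form $Q$ is invariant under $M^1$, so $\pi_k$ is the orthogonal projector for $Q$. Since $Y$ is a direct summand of $H$, its dual lattice satisfies
$$Y^\vee=\pi_k(H^\vee)\subseteq\pi_k(H)\subseteq e^{-1}Y\,.$$
Thus $Q':=\delta^{2k}Q$ is a positive definite integral form on $Y$, with discriminant at most $(e\delta^{2k})^r$, where $r\leqslant 2^n$ is the rank of $Y$. By Hermite's inequality, $Y$ has a basis $y_1,\dots,y_r$ such that
$$\prod_{i=1}^rQ'(y_i,y_i)\leqslant(4/3)^{r(r-1)/2}\,(e\delta^{2k})^r\,.$$
Each factor on the left is a positive integer, so each is bounded by the right-hand side. We conclude by the bound on $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-disc}]
The integer $D(M_{\Q_\ell})=D(M)$ does not depend on $\ell$. By Lemma \ref{lem-envelope} and Proposition \ref{prop-disc}, the discriminant $\Delta(A)$ divides $D(M)\cdot N^{2\dim M}$. The first assertion then follows from Lemma \ref{lem-DM} and Theorem \ref{thm-defect}. If $\ell\nmid2N$ we have $d_\ell=1$, and we apply the second part of Proposition \ref{prop-disc} to the two envelopes $M_{\Q_\ell}$ and $G_\ell$.
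\end{proof}

\begin{exa}\label{exa-mumford}
Let $A$ be a Hodge generic member of one of Mumford's families of fourfolds \cite{Mum}. Then $\End(A)=\Z$, and $M^{\ad}$ is the Weil restriction of the projective unit group of a quaternion algebra $\mathcal Q$ over a totally real cubic field $F$. For $\ell\nmid 2N$ the group $M_{\Q_\ell}$ has a reductive model, so it is quasi-split and splits over an unramified extension. This means that $F$ is unramified at $\ell$ and that $\mathcal Q$ is split at all primes above $\ell$. Consequently the discriminant of $F$ and the norm of the discriminant of $\mathcal Q$ are at most $c\cdot B(A)^\kappa$, with absolute constants $c$ and $\kappa$.
\end{exa}

\subsection{The procedures}

\begin{proof}[Proof of Theorem \ref{thm-compute}]
We equip $A$ with the polarization given by the projective embedding. From its degree and an upper bound for $h(A)$, we compute an upper bound $b$ for the norms in Theorem \ref{thm-hodge}. Using an approximation of $J$, we find a finite subset of $H^{2k}(A(\C),\Z)$ which contains all classes of norm at most $b$. We apply Lemma \ref{lem-single} to each of its elements. By Theorem \ref{thm-hodge}, those which are Hodge classes generate $\Hdg^k(A)$. Doing the same for $A^2$ and $A^4$, we obtain $\m$ from Lemma \ref{lem-recover}.
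\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-decide}]
Fix a prime $\ell$. By \cite[Theorem 4.3]{LP95}, the Mumford--Tate conjecture holds for $A$ if and only if $G_\ell$ and $M$ have the same rank. We compute $\m$ by Theorem \ref{thm-compute}, and we run the following two searches in parallel.

\emph{The search for a proof.} We look for an integer $j\geqslant2$ such that
\begin{equation}\label{eq-level}
[K(A[\ell^{j+1}]):K(A[\ell^j])]=\ell^{\dim M}\,.
\end{equation}
The left-hand side is $a_j(\Gamma_\ell)$, and $\Gamma_\ell$ is open in $G_\ell(\Q_\ell)$ by a theorem of Bogomolov \cite{Bog}. By Lemma \ref{lem-level} such an integer exists if and only if $\dim G_\ell=\dim M$, that is, if and only if the conjecture holds for $A$.

\emph{The search for a disproof.} We look for $f\in\Q[X_1,\dots,X_n]$ and $x\in\m$ such that $f\circ\chi$ vanishes on $\Gamma_\ell$ while the real number $f(\chi(\exp x))$ is nonzero. The first condition is decided by Lemma \ref{lem-faltings}, and the second, when true, is verified by a numerical approximation. Such a pair shows $G_\ell\neq M_{\Q_\ell}$.

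Conversely, suppose that the conjecture fails. The Zariski closures of $\chi(G_\ell)$ and $\chi(M)$ have dimension equal to the ranks of the two groups, so the former is strictly smaller. By the Chebotarev Density Theorem it is the Zariski closure of the set of Frobenius polynomials, hence it is defined over $\Q$. So for some $f$ with rational coefficients the function $f\circ\chi$ vanishes on $\Gamma_\ell$ but not on $M$. The set $\exp(\m)$ is dense in a neighbourhood of the identity in $M(\R)$, thus it is Zariski dense in $M$ and a suitable $x$ exists.

Exactly one of the two searches terminates, which proves the first assertion. Now suppose that \eqref{eq-level} holds for $j=n_0$, and write $\Gamma':=M(\Q_\ell)\cap\GL(T_\ell A)$. For all $j\geqslant n_0$, Lemma \ref{lem-level} gives
$$\ell^{\dim M}\leqslant a_j(\Gamma_\ell)\leqslant a_j(\Gamma')\leqslant\ell^{\dim M}\,.$$
So $\Gamma_\ell[n_0]$ is dense in $\Gamma'[n_0]$. Since it is closed, the two groups are equal.
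\end{proof}

\end{document}
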